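# The exceptional series is finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne conjectured that the representation categories of the exceptional Lie groups belong to a one-parameter family of tensor categories. We disprove this conjecture. The category defined by the Jacobi identity and the exceptional quartic relation is zero unless its dimension parameter is one of 22 explicit integers. We also prove that in dimensions 14, 52, 78, 133 and 248 the same relations give a complete presentation of the representation category of the automorphism group of $\mathfrak g_2,\mathfrak f_4,\mathfrak e_6,\mathfrak e_7,\mathfrak e_8$ respectively. No computer calculation is used.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic zero. A *category* means an essentially small, $K$-linear, additive, idempotent complete, rigid symmetric monoidal category. Functors are $K$-linear and symmetric monoidal. We do not assume that categories are abelian, that Hom spaces are finite-dimensional, or that $\operatorname{End}(\mathbf 1)=K$.

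Let $d\in K\setminus\{-2\}$. A Lie algebra $\mathfrak g$ in a category is *exceptional of dimension $d$* if $\dim\mathfrak g=d$, its Killing form $B$ is nondegenerate, and

$$\operatorname{tr}(\operatorname{ad}x)^4=\frac{5}{2(d+2)}\,B(x,x)^2 \tag{1}$$

as morphisms $S^4\mathfrak g\to\mathbf 1$. The constant is forced: contracting two arguments in $\operatorname{tr}(\operatorname{ad}x)^4=cB(x,x)^2$ gives $10B=4(d+2)cB$.

Let $\mathcal D_d$ be the universal category containing such a Lie algebra. Its morphisms between tensor powers of $\mathfrak g$ are linear combinations of trivalent graphs. The relations are antisymmetry, the Jacobi identity, circle $=d$, the bigon relation saying that the metric is the Killing form, and the polarization of (1). One then adds direct sums and summands.

The Lie (super)algebras $0$, $\mathfrak{osp}(1|2)$, $\mathfrak{sl}_2$, $\mathfrak{sl}_3$, $\mathfrak g_2$, $\mathfrak{so}_8$, $\mathfrak f_4$, $\mathfrak e_6$, $\mathfrak e_7$, $\mathfrak e_8$ show that $\mathcal D_d\ne0$ for $d$ in

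$$\mathcal E=\{0,1,3,8,14,28,52,78,133,248\}.$$

### Previous work

Following Vogel [V], Deligne [D2] found uniform decomposition and dimension formulas for the tensor powers of the exceptional Lie algebras; see also Cvitanović [Cv]. He conjectured that they come from a semisimple tensor category over $\mathbb Q(\lambda)$, generated by an exceptional Lie algebra of dimension $-2(\lambda+5)(\lambda-6)/(\lambda(\lambda-1))$. The diagrammatic problem has two parts [CdM2, MST]. *Consistency* asks whether the generic category is nonzero. *Sufficiency* asks whether the relations evaluate every closed graph.

Cohen and de Man [CdM1] verified the numerical predictions through the fourth tensor power. Landsberg and Manivel proved infinite families of dimension formulas [LM1] and interpreted the decompositions geometrically [LM2]. Westbury [W2] recently extended the uniform structure to the fifth power. He observed that some of its characters become reducible for particular groups, and left open whether it continues.

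On the negative side, Thurston [T] announced, and Westbury [W1] established, by computer calculations, that the analogous categories for the first two rows of the magic square collapse generically. Those results do not cover Deligne's series, which is the fourth row.

As for presentations, Kuperberg [Ku] gave one for $G_2$ using its fundamental representations. Gandhi, Savage and Zainoulline [GSZ] constructed a full and essentially surjective diagrammatic functor for $F_4$. To my knowledge, consistency was open, and sufficiency was open even at $d=248$.

### Results

Put

$$\mathcal N=\{-242,-244,-245,-247,-252,-258,-272,-296,-322,-377,-434,-492\}.$$

**Theorem A.** *If $d\notin\mathcal E\cup\mathcal N$, then $\mathcal D_d=0$. In particular, no nonzero category contains an exceptional Lie algebra of transcendental dimension, and Deligne's conjecture is false.*

Thus, when $d$ is an indeterminate, the diagram relations imply $P(d)\cdot\varnothing=0$ for some nonzero polynomial $P$.

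**Theorem B.** *Let $\mathfrak l$ be one of $\mathfrak g_2,\mathfrak f_4,\mathfrak e_6,\mathfrak e_7,\mathfrak e_8$, and let $d=\dim\mathfrak l$. The natural functor $\mathcal D_d\to\operatorname{Rep}(\operatorname{Aut}\mathfrak l)$ is an equivalence.*

So at these five points every closed graph can be evaluated. Moreover, every identity among invariant tensors of $\mathfrak l$ follows from the defining relations, which have at most four legs.

I do not decide whether $\mathcal D_d$ vanishes for the twelve values in $\mathcal N$. For realizations in abelian categories, Proposition 6.1 excludes all of them except $-244,-245,-247,-258$.

### Method

In §3 we show that the analogue of the cone of highest weight vectors in $\mathfrak g$ has a coordinate ring that is nonzero in every degree. This allows us, in §4, to enlarge the category so that $\mathfrak g$ acquires an actual long root vector. In §5 we grow a root system from this vector. If it reaches $D_4$, triality produces a composition algebra, and Hurwitz's theorem restricts $d$.

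Adjoining vectors to a category is a technique of Deligne [D1, §7]. Our closed categories are elementary analogues of the Nullstellensatzian objects of [BSY, BHR]. Extremal elements are studied in [CSUW]. The last step reverses the triality construction of [LM1] and is in the spirit of Rost [R].

## 2. Conventions

Formulas with variables $x,y,\ldots\in\mathfrak g$ are shorthand for identities between morphisms, after polarization. A *vector* of an object $U$ is an actual element of $\Gamma(U)=\operatorname{Hom}(\mathbf 1,U)$. An object is *trivial* if it is isomorphic to some $\mathbf 1^{\oplus n}$.

Let $\mathfrak g$ be exceptional of dimension $d$ in a nonzero category $\mathcal C$. Choose a root $h$ of

$$(d+2)(h+6)=10h^2. \tag{2}$$

Then $h\neq0,-6$. For the simple Lie algebras listed above, one of the two roots is the dual Coxeter number. Call $h$ *regular* if

$$h\notin\mathbb Z_{\le1}\ \cup\ \tfrac32\mathbb Z_{\le0}\ \cup\ \tfrac65\mathbb Z_{\le1}.$$

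Put $\beta=h/3+2\neq 0$ and $(x,y)=B(x,y)/2h$. Write $X=\operatorname{ad}x$, $Y=\operatorname{ad}y$, and so on. Then

$$\operatorname{tr}X^2=2h(x,x),\qquad \operatorname{tr}X^4=3\beta(x,x)^2,\qquad \beta d=2(h+1)(2h-\beta). \tag{3}$$

Since adjoint operators are skew, $\operatorname{tr}X=0$ and $\operatorname{tr}XYZ=\frac12\operatorname{tr}[X,Y]Z=h([x,y],z)$.

Write $I=\sum e_a\otimes e_a$ for the copairing of $(\ ,\ )$. The Casimir $C=\sum e_ae_a$ acts on $\mathfrak g$ by $2h$. Let $\Omega=\sum\operatorname{ad}e_a\otimes\operatorname{ad}e_a$, a self-adjoint endomorphism of $\mathfrak g\otimes\mathfrak g$. Identify $y\otimes z$ with the operator $x\mapsto(y,x)z$. Then $I$ is the identity operator, $\Omega I=-2hI$, and

$$\Omega(y\otimes z)\,x=[[y,x],z]. \tag{4}$$

**Lemma 2.1.** *For $T\in S^2\mathfrak g$ we have $(\Omega+\beta)(\Omega-2)T=\beta\operatorname{tr}(T)I$.*

*Proof.* By (4), $\Omega(x\otimes x)=-X^2$. Hence
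$$(\Omega(x\otimes x),z\otimes z)=([x,z],[x,z]),\qquad(\Omega^2(x\otimes x),z\otimes z)=\operatorname{tr}X^2Z^2.$$
From (3) we obtain
$$4\operatorname{tr}X^2Z^2+2\operatorname{tr}XZXZ=6\beta(x,x)(z,z)+12\beta(x,z)^2,$$
$$2\operatorname{tr}XZXZ-2\operatorname{tr}X^2Z^2=2h([x,z],[x,z]).$$
Subtracting gives $(\Omega^2+\frac h3\Omega-2\beta)T=\beta\operatorname{tr}(T)I$. ∎

We embed $\mathcal C$ fully faithfully in the abelian category $\widehat{\mathcal C}$ of linear presheaves, with Day convolution. Its tensor product preserves colimits, and objects of $\mathcal C$ are compact and projective in it. Images, kernels and quotients below are taken in $\widehat{\mathcal C}$.

## 3. The cone of extremal elements

Assume $h\ne-1$. Let $Q=(\Omega-2)S^2\mathfrak g$. This is a $\mathfrak g$-submodule containing $I$. Define

$$\mathcal O=\bigoplus_{k\ge0}\mathcal O_k=\operatorname{Sym}(\mathfrak g)/(Q),\qquad W=\bigoplus_k W_k,\quad W_k=\mathcal O_k\otimes\mathfrak g.$$

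Extend the bracket and the form $\mathcal O$-linearly to $W$. In this section $x\in\Gamma(W_1)$ denotes the tautological invariant vector $I$. Thus $(y,x)$ is the generator of $\mathcal O_1$ corresponding to $y\in\mathfrak g$. The relations of $\mathcal O$ say that $(\Omega-2)(x\otimes x)=0$, that is,

$$[x,[x,w]]=-2(x,w)x. \tag{5}$$

Since $\Omega=2$ on $\mathcal O_2$, the Casimir acts on $\mathcal O_k$ by $c_k=2k(k+h-1)$. On $W_k$ we therefore have

$$C=c_k+2h+2M,\qquad M=\sum e_a\otimes\operatorname{ad}e_a. \tag{6}$$

In particular, $M$ preserves every $\mathfrak g$-submodule of $W_k$ and commutes with equivariant endomorphisms.

Define $\delta:\mathcal O_k\to W_k$ by $\delta f=\sum(e_a\cdot f)\otimes e_a$. This is a derivation with $\delta(y,x)=[y,x]$. For $f\in\mathcal O$ and $T\in\mathfrak g\otimes\mathfrak g$, the Leibniz rule gives

$$M(f\,Tx)=f\,(\Omega T)x+[\delta f,Tx]. \tag{7}$$

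Let $\mu_k:W_k\to\mathcal O_{k+1}$ be the epimorphism $w\mapsto(w,x)$, and let $J_k$ be its kernel. Then $J_0=0$. The algebra $\mathcal O$ is the quotient of the tensor algebra by the quadratic relations $\Lambda^2\mathfrak g\oplus Q$. So for $k\ge1$,

$$J_k=\mathcal O_{k-1}\cdot(\Lambda^2\mathfrak g\oplus Q)x. \tag{8}$$

Consider the graded subobjects

$$R=\mathcal Ox\ \subset\ N=R+[x,W]\ \subset\ P=N+\mathcal O\cdot Qx\ \subset\ J.$$

They are stable under both $\mathcal O$ and $\mathfrak g$.

**Lemma 3.1.** *For $k\ge1$:*

1. $[x,P]\subset R$;
2. $(M-k+1)J_k\subset P_k$;
3. $(M+\beta)P_k\subset N_k$;
4. $\delta\mathcal O_k\subset N_k$, *and* $(M+k+h)N_k\subset R_k+\delta\mathcal O_k$.

*Proof.* (1) If $T\in Q$, then $[\operatorname{ad}y,T]\in Q$, so
$$0=([\operatorname{ad}y,T]x,x)=-2(y,[x,Tx]).$$
Thus $[x,Tx]=0$. Together with (5), this proves (1).

(2) Put $S=(\Omega-2)(y\otimes z+z\otimes y)\in Q$. By (4) and the Jacobi identity,
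$$Sx=2[[y,x],z]+[[z,y],x]-2(y,x)z-2(z,x)y.$$
Extending $\mathcal O$-linearly in $z$, we find $[[y,x],w]\equiv(y,x)w\pmod P$ for $w\in J$. Hence
$$[\delta f,w]\equiv(k-1)fw\pmod P\qquad(f\in\mathcal O_{k-1},\ w\in J).$$
For $T=y\otimes z-z\otimes y$ we have $Tx\in J$ and $(\Omega T)x=[[y,z],x]\in N$. So (7) gives $M(fTx)\equiv(k-1)fTx\pmod P$. Now use (8).

(3) Let $T\in Q$. By Lemma 2.1, $(\Omega T)x\equiv-\beta Tx\pmod R$. Since $[x,Tx]=0$, we have $[[y,x],Tx]=-[x,[y,Tx]]\in N$. Hence $[\delta f,Tx]\in N$, and (7) gives the claim.

(4) Define $\nabla:S^k\mathfrak g\to W_{k-1}$ by
$$\nabla(y_1\cdots y_k)=\sum_i\prod_{j\ne i}(y_j,x)\,y_i.$$
If $F\in S^k\mathfrak g$ has image $f\in\mathcal O_k$, then $\mu_{k-1}\nabla F=kf$ and $[\nabla F,x]=\delta f$. Therefore $W_{k-1}=\operatorname{im}\nabla+J_{k-1}$, and
$$N_k=R_k+\delta\mathcal O_k+[x,J_{k-1}].$$
The map $\operatorname{ad}x$ commutes with $C$. By (6), for $w\in J_{k-1}$,
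$$(M+k+h)[x,w]=[x,(M-k+2)w].$$
This lies in $R_k$ by (2) and (1). ∎

Let $\operatorname{Tr}:\operatorname{End}(W_k)\to\operatorname{End}(\mathcal O_k)$ be the partial trace over $\mathfrak g$. Set

$$r_k=\frac{(2k+h+1)(k+h-1)(3k+2h)(2k+2h-\beta)}{(2k+h-1)(k+1)(3k+h)(2k+\beta)}.$$

If $h$ is regular, all eight factors are nonzero for every $k\ge0$.

**Proposition 3.2.** *Let $h$ be regular. For every $k\geq 0$, the map $\mu_k$ has an equivariant section $s_k$ with $\operatorname{Tr}(s_k\mu_k)=r_k\,\mathrm{id}$. Consequently $\mathcal O_k\ne0$ for all $k$.*

*Proof.* The last assertion follows from the first: if $\mathcal O_{k+1}=0$, then $\mathcal O_k=0$, whereas $\mathcal O_0=\mathbf 1$.

The map $\mu_0$ is an isomorphism, and $r_0=d$ by (3). Let $k\ge1$, and suppose that $s_{k-1}$ has been constructed. Write $\kappa=c_k/2=k(k+h-1)$.

*Two idempotents.* Let $\sigma:W_k\to\mathcal O_k$ be $f\otimes y\mapsto y\cdot f$. Then $\sigma\delta=\operatorname{Tr}(\delta\sigma)=c_k$. So $\pi_0=\delta\sigma/c_k$ is an equivariant idempotent with image $\delta\mathcal O_k$, and $\operatorname{Tr}\pi_0=1$.

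Let $\iota:\mathcal O_{k-1}\to W_k$ be $f\mapsto fx$. Let $\rho:W_k\to\mathcal O_{k-1}$ be $f\otimes y\mapsto(s_{k-1}f,y)$. Then
$$\rho\iota=\operatorname{Tr}(s_{k-1}\mu_{k-1})=r_{k-1},\qquad\operatorname{Tr}(\iota\rho)=\mu_{k-1}s_{k-1}=1.$$
So $\pi_1=\iota\rho/r_{k-1}$ is an equivariant idempotent with image $R_k$, and $\operatorname{Tr}\pi_1=1/r_{k-1}$.

By (6), $M$ acts on the images of $\pi_0$ and $\pi_1$ by $-h$ and $-2(k+h-1)$ respectively. These scalars differ, so $\pi_0\pi_1=\pi_1\pi_0=0$. Also by (6), $\mu_kM=2k\mu_k$.

*The section.* Put
$$\varphi(z)=(z-k+1)(z+\beta)(z+k+h),\qquad\Phi=(1-\pi_0-\pi_1)\varphi(M).$$
Lemma 3.1 shows that $\Phi$ kills $J_k$. Moreover $\mu_k\Phi=\varphi(2k)\mu_k$, and
$$\varphi(2k)=(k+1)(2k+\beta)(3k+h)\ne0.$$
Thus $\Phi=\varphi(2k)s_k\mu_k$ for an equivariant section $s_k$ of $\mu_k$.

*Its trace.* The trace identities of §2 give
$$\operatorname{Tr}1=d,\qquad\operatorname{Tr}M=0,\qquad\operatorname{Tr}M^2=4h\kappa,\qquad\operatorname{Tr}M^3=-2h^2\kappa.$$
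For the last one, use
$$\sum([e_a,e_b],e_c)\,e_ae_be_c=\tfrac12\sum([e_a,e_b],e_c)\,[e_a,e_b]e_c=-hC.$$
Since $\varphi(z)=(z^2+(h+1)z+h-\kappa)(z+\beta)$, we obtain from (3)

$$\begin{aligned}\operatorname{Tr}\varphi(M)-\varphi(-h)&=-2h^2\kappa+4h\kappa(h+1+\beta)+\beta d(h-\kappa)-\kappa(h-\beta)\\&=6(2h+1)\kappa+h\beta d.\end{aligned} \tag{9}$$

Put $u=2k+h-1$. The numerator of $r_k$ is
$$\Pi(u)=\tfrac34(u+2)(u+h-1)\left(u+\tfrac h3+1\right)\left(u+\tfrac{2h}3-1\right).$$
The expression $(\Pi(u)-\Pi(-u))/u$ equals $\frac32(2h+1)u^2$ plus a term independent of $u$. At $k=0$ its value is $2h(h+1)(2h-\beta)=h\beta d$. Since $u^2=4\kappa+(h-1)^2$, it equals (9).

Finally, direct substitution gives
$$\frac{\varphi(-2(k+h-1))}{r_{k-1}}=-\frac{(2k+h-3)\,k\,(3k+h-3)(2k-2+\beta)}{u}=-\frac{\Pi(-u)}u.$$
Subtracting this from (9), we conclude that

$$\operatorname{Tr}\Phi=\Pi(u)/u. \tag{10}$$

This equals $\varphi(2k)r_k$, as required. ∎

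As a check, $\dim\mathcal O_k=r_0\cdots r_{k-1}$ is the formula of [LM1] for the Cartan powers of $\mathfrak g$. For $h=30$ it begins $1,248,27000$.

## 4. Closed categories

For a commutative algebra $\mathcal A$ in $\widehat{\mathcal C}$, let $\mathcal C_{\mathcal A}$ be the idempotent completion of the category with the objects of $\mathcal C$ and with morphisms $\operatorname{Hom}(U,\mathcal A\otimes U')$. There is a base change functor $\mathcal C\to\mathcal C_{\mathcal A}$.

**Lemma 4.1.**

1. *For $v\in\Gamma(U)$ there is a functor $\mathcal C\to\mathcal C'$ under which $v$ acquires a left inverse, and which kills a morphism $f$ only if $f\otimes v^{\otimes k}=0$ for some $k$. In particular, $\mathcal C'\neq0$ if all $v^{\otimes k}$ are nonzero.*
2. *For any $U$ there is a functor $\mathcal C\to\mathcal C'$ under which $U$ acquires a summand $\mathbf 1$, with the following properties. If all $S^kU$ are nonzero, then $\mathcal C'\ne0$. If $\dim U$ is a positive integer, the functor is faithful.*

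*Proof.* (1) Take $\mathcal A=\operatorname{Sym}(U)[v^{-1}]$. The natural map $U\to\mathcal A$ is a morphism $U\to\mathbf 1$ in $\mathcal C_{\mathcal A}$ whose composite with $v$ is invertible. The localization is a filtered colimit, and the $k$th power of $v$ in $\operatorname{Sym}(U)$ is $v^{\otimes k}$. Compactness gives the assertion about $f$.

(2) First pass to $\mathcal C_{\operatorname{Sym}(U^*)}$, and then apply (1) to the tautological vector of $U$. Its $k$th tensor power is the coevaluation of $S^kU$. This is nonzero if $S^kU\ne0$. If $\dim U=n$ is a positive integer, it is split injective in $\mathcal C$, since $\dim S^kU=\binom{n+k-1}k\neq 0$. ∎

Call a category *closed* if it satisfies the following conditions.

- **(C1)** $F=\operatorname{End}(\mathbf 1)$ is an algebraically closed field.
- **(C2)** Every nonzero vector has a left inverse.
- **(C3)** If $\Gamma(U)=0$, then $S^kU=0$ for some $k$.

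**Lemma 4.2.** *Every nonzero category admits a functor to a closed category.*

*Proof.* To obtain (C1) and (C2), extend scalars along a homomorphism from $\operatorname{End}(\mathbf 1)$ to an algebraically closed field. Then divide by the negligible morphisms and complete idempotents. Both conditions pass to colimits of chains of categories.

Now well-order the objects and treat them by transfinite induction, taking colimits at limit stages. If the current image of $U$ has all symmetric powers nonzero, apply Lemma 4.1(2) and restore (C1) and (C2). At the end, each original object has either a summand $\mathbf 1$ or a vanishing symmetric power. This property is preserved by functors. Repeat the whole procedure countably many times and take the colimit. ∎

In a closed category, call $U$ *odd* if $\Gamma(U)=0$.

**Lemma 4.3.** *In a closed category:*

1. *If $U$ is odd, then $\dim U\in\mathbb Z_{\le0}$, and $\dim U=0$ only if $U=0$.*
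2. *If $\dim_F\Gamma(U)=n<\infty$, then $U$ is the sum of $\mathbf 1^{\oplus n}$ and an odd object. Thus $\dim U\in\mathbb Z_{\le n}$, and $U$ is trivial if $\dim U=n$.*
3. *A tensor product of two odd objects is trivial. A tensor product of three is odd.*
4. *A perfect pairing of objects induces a nondegenerate pairing of their spaces of vectors.*

*Proof.* (1) The partial trace of the symmetrizer of $U^{\otimes k}$ is $(\dim U+k-1)/k$ times the symmetrizer of $U^{\otimes(k-1)}$. If $k$ is minimal with $S^kU=0$, it follows that $\dim U=1-k$. The same argument shows that an object with a vanishing exterior power has dimension in $\mathbb Z_{\ge0}$.

(2) If $v_1,\dots,v_n$ are linearly independent vectors, (C2) shows that evaluation $\operatorname{Hom}(U,\mathbf 1)\to F^n$ is surjective. So these vectors split off $\mathbf 1^{\oplus n}$.

(3) Suppose $S^kU=S^kU'=0$. Cauchy's formula reads
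$$\Lambda^n(U\otimes U')=\bigoplus_{\lambda\vdash n}S_\lambda U\otimes S_{\lambda'}U'.$$
This vanishes for $n>(k-1)^2$, because $\lambda$ or its transpose $\lambda'$ then has a row of length at least $k$. By the proof of (2), $\Gamma(U\otimes U')$ is finite-dimensional. The odd complement has a vanishing exterior power, so it has dimension zero and vanishes by (1).

(4) This is (C2). ∎

A vector $e\in\Gamma(\mathfrak g)$ is *extremal* if $e\ne0$ and

$$(\operatorname{ad}e)^2=-2(e,\cdot)\,e\quad\text{in }\operatorname{End}(\mathfrak g). \tag{11}$$

**Corollary 4.4.** *If $h$ is regular, $\mathcal C$ admits a functor to a closed category in which $\mathfrak g$ has an extremal vector.*

*Proof.* In $\mathcal C_{\mathcal O}$ the tautological vector $x$ satisfies (11), by (5). Its $k$th tensor power corresponds to the epimorphism $\mathfrak g^{\otimes k}\to\mathcal O_k$, so it is nonzero by Proposition 3.2. Apply Lemmas 4.1(1) and 4.2. ∎

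## 5. Growing a root system

In this section $\mathcal C$ is closed and $\mathfrak g$ has an extremal vector. The space $L=\Gamma(\mathfrak g)$ is an ordinary Lie algebra over $F$, possibly infinite-dimensional, and it acts on the object $\mathfrak g$. If $v\in L$ is ad-nilpotent on $\mathfrak g$, then $\exp(\operatorname{ad}v)$ is an automorphism of $\mathfrak g$ and preserves extremality.

**Lemma 5.1.** *Let $e$ be extremal, let $y\in L$ satisfy $(e,y)=1$, and put $H=[e,y]$. There is an extremal $f\in F[\operatorname{ad}H]\,y$ such that $(e,H,f)$ is an $\mathfrak{sl}_2$-triple.*

*Proof.* This is Morozov's argument. By (11), $[H,e]=2e$. Write $E=\operatorname{ad}e$ and $T=\operatorname{ad}H$. Then $E^3=0$ and
$$[E^{n+1},Y]=(n+1)(T-n)E^n.$$
So $T-n$ maps $\ker E\cap E^nL$ into $\ker E\cap E^{n+1}L$. Hence $T(T-1)(T-2)=0$ on $\ker E$, and $T+2$ has a polynomial inverse $p(T)$ there.

The vector $z=(T+2)y$ lies in $\ker E$. Then $f=y-p(T)z$ satisfies $[e,f]=H$ and $[H,f]=-2f$. An $\mathfrak{sl}_2$-action with $e^3=0$ factors through a finite-dimensional quotient of the enveloping algebra. So the Weyl automorphism is defined on $\mathfrak g$. It carries $e$ to $-f$, so $f$ is extremal. ∎

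Call a subalgebra $\mathfrak s\subset L$, with a chosen Cartan subalgebra, *admissible* if it is finite-dimensional, semisimple and simply laced, and its root vectors $e_\alpha$ are extremal. By Lemma 5.1 there is one of type $A_1$.

For admissible $\mathfrak s$, root vectors act nilpotently on $\mathfrak g$ and coroots act algebraically. By the PBW theorem, the enveloping algebra acts through a finite-dimensional quotient, which is semisimple. So $\mathfrak g$ is a finite sum of ordinary irreducible $\mathfrak s$-modules tensored with multiplicity objects.

If $[e_\alpha,e_{-\alpha}]=H_\alpha$ is the coroot, (11) gives $(e_\alpha,e_{-\alpha})=1$ and $(H_\alpha,H_\alpha)=2$. Hence
$$\mathfrak g=\mathfrak s\oplus\mathfrak p,\qquad\mathfrak p=\mathfrak s^\perp.$$
By (11), $(\operatorname{ad}e_\alpha)^2=0$ on $\mathfrak p$. Therefore every weight $\nu$ of $\mathfrak p$ is zero or minuscule:

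$$\nu(H_\alpha)\in\{-1,0,1\}\quad\text{for all roots }\alpha. \tag{12}$$

The weight objects $\mathfrak p_\nu$ and $\mathfrak p_{-\nu}$ are dual. Weyl conjugate weights have isomorphic weight objects, and $\mathfrak p_0$ is the centralizer of $\mathfrak s$.

**Lemma 5.2.** *Let $e_i,H_i,f_i$ $(i\ge1)$ be Chevalley generators of an admissible $\mathfrak s$. Suppose that $\Gamma(\mathfrak p_\nu)$ contains an extremal vector, with $\nu$ antidominant. Extend the Dynkin diagram by a node joined to those $i$ with $\nu(H_i)=-1$. If the new diagram has finite type, there is an admissible subalgebra of that type.*

*Proof.* Let $e_0$ be the extremal vector. Apply Lemma 5.1 with $y\in\Gamma(\mathfrak p_{-\nu})$, obtaining a triple $(e_0,H_0,f_0)$. Then $H_0$ has weight zero and $f_0\in\Gamma(\mathfrak p_{-\nu})$. When $\nu=0$, this uses that $\mathfrak p_0$ is a subalgebra.

We check Serre's relations. By (12),
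$$[e_0,f_i]=[f_0,e_i]=0,\qquad(\operatorname{ad}e_i)^{1-\nu(H_i)}e_0=0.$$
By (11), $(\operatorname{ad}e_0)^2e_i=0$. No root is a weight of $\mathfrak p$, so $[H_0,e_i]$ is a multiple of $e_i$. Its coefficient is
$$([H_0,e_i],f_i)=(H_0,H_i)=([H_i,e_0],f_0)=\nu(H_i).$$
The relations for the $f$'s follow in the same way.

Serre's theorem gives a homomorphism from the semisimple Lie algebra of the new type into $L$. It is injective because it kills no generator. Every root vector is conjugate to a multiple of a simple root vector, so it is extremal. ∎

We write $D_2=A_1\times A_1$ and $D_3=A_3$, and use the standard roots $\pm\varepsilon_i\pm\varepsilon_j$ of $D_r$. Let $\nu$ be a nonzero minuscule weight in types $A_1$ and $A_2$, and let $\nu=\varepsilon_1$ in type $D_r$.

**Lemma 5.3.** *Either there is an admissible subalgebra of type $D_4$, or there is one of type $A_1,A_2,D_2$ or $D_3$ with $\dim_F\Gamma(\mathfrak p_\nu)\le1$.*

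*Proof.* Suppose that $\mathfrak s$ has one of the four smaller types and $\dim_F\Gamma(\mathfrak p_\nu)\ge2$. Choose a root $\alpha$ with $\nu(H_\alpha)=-1$. Then $\alpha+n\nu$ is a root, where $n=4,3,2,2$ in the respective cases.

The map $v\mapsto(\operatorname{ad}v)^ne_\alpha$ on $\Gamma(\mathfrak p_\nu)$ is a homogeneous polynomial with values in a line. It therefore has a zero $v\ne0$. Since $v$ has $H_\alpha$-weight $-1$, we have $[v,e_\alpha]\neq0$. So the last nonzero vector $e'=(\operatorname{ad}v)^je_\alpha$ has $0<j<n$.

The vector $v$ is ad-nilpotent because its weight is nonzero. Thus $\exp(s\operatorname{ad}v)e_\alpha$ satisfies (11) for every $s\in F$. Taking the coefficient of $s^{2j}$ shows that $e'$ is extremal. We apply Lemma 5.2 to a Weyl conjugate of $e'$.

- In type $A_1$ with $j=1$ or $3$, the weight of $e'$ is $\pm\alpha/2$, and we obtain $A_2$.
- In type $A_1$ with $j=2$, the weight is zero and $(e',H_\alpha)=-([v,e_\alpha],v)=0$. So $e'\in\Gamma(\mathfrak p_0)$, and we obtain $D_2$.
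- In type $A_2$, the weight is nonzero and minuscule, and we obtain $A_3=D_3$.
- In type $D_r$, the weight is conjugate to $\varepsilon_1$, and we obtain $D_{r+1}$.

Start from $A_1$ and iterate. ∎

Put $m=h/3-2$.

**Lemma 5.4.**

1. *We have $\dim\mathfrak p_\nu=2h-4$ in type $A_1$, $\dim\mathfrak p_\nu=h-3$ in type $A_2$, and $\dim\mathfrak p_\nu=m+8-2r$ in type $D_r$.*
2. *In type $A_1$, the object $V=\mathfrak p_{\alpha/2}$ has a nondegenerate alternating form, and $\mathfrak p_0$ is a summand of $S^2V$.*
3. *For any nonzero admissible $\mathfrak s$, if all weight objects of $\mathfrak p$ of nonzero weight are trivial, then $\mathfrak g$ is trivial.*

*Proof.* (1) Let $V$ be the $1$-eigenobject of $\operatorname{ad}H_\alpha$ on $\mathfrak g$. By (3), $8+2\dim V=4h$. In type $A_2$, the object $V$ consists of two root lines and two weight objects of dimension $\dim\mathfrak p_\nu$. This gives the first two formulas.

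In type $D_r$, let $T$ be the adjoint action of the Cartan element $\varepsilon_1$, which has norm $1$. Its eigenvalues lie in $\{0,\pm\frac12,\pm1\}$. Computing $\operatorname{tr}(4T^4-T^2)$ by weights and by (3) gives
$$3\bigl(4(r-1)+2\dim\mathfrak p_\nu\bigr)=2h+24,$$
which is the third formula.

(2) The form is $(v,[e_{-\alpha},v'])$. It is preserved by $\mathfrak p_0$, giving a morphism $\mathfrak p_0\to\mathfrak{sp}(V)\cong S^2V$. For $y\in\mathfrak p_0$, take the part quadratic in $y$ of the quartic identity (3) at $H_\alpha+y$. It reads
$$\operatorname{tr}_VY^2=\beta(y,y).$$
Since $\beta\neq0$, the morphism is split injective.

(3) The object $V$ in the proof of (1) is then trivial. Apply (2) to the $\mathfrak{sl}_2$ of the root $\alpha$. ∎

In type $D_4$, let $V_1,V_2,V_3$ be the three eight-dimensional representations. Then
$$\mathfrak g=\mathfrak{so}_8\oplus\mathfrak p_0\oplus\bigoplus_{i=1}^3V_i\otimes U_i.$$
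Each $U_i$ carries a nondegenerate symmetric form. By Lemma 5.4(1) and triality, $\dim U_i=m$.

**Lemma 5.5.** *If no $U_i$ is odd, then $m\in\{1,2,4,8\}$ and all the $U_i$ are trivial.*

*Proof.* Let $\tau$ be the invariant trilinear form on $V_1\otimes V_2\otimes V_3$, which is unique up to a scalar. On the three summands $V_i\otimes U_i$, the form $([\cdot,\cdot],\cdot)$ equals $\tau\otimes t$ for some
$$t:U_1\otimes U_2\otimes U_3\to\mathbf 1.$$
The morphism $t$ defines a product from any two of the $U_i$ to the third.

*The composition law.* For $v\in V_1$ and $a\in U_1$, let $\gamma_v:V_2\to V_3$ and $t_a:U_2\to U_3$ be the maps defined by $\tau$ and $t$. Then $\operatorname{ad}(v\otimes a)$ acts as $\gamma_v\otimes t_a$ on $V_2\otimes U_2$, and as $-\gamma_v^*\otimes t_a^*$ on $V_3\otimes U_3$.

Choose orthonormal $v,v'\in V_1$. The $\mathfrak p_0$-component of $[v\otimes a,v'\otimes a']$ is proportional to $(v,v')$, so it vanishes. Invariance of the form then gives
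$$[v\otimes a,v'\otimes a']=(a,a')z,$$
where $z\in\mathfrak{so}_8$ is a nonzero multiple of $v\wedge v'$. On the half-spin representation $V_2$, the element $z$ acts as a nonzero multiple of the invertible operator $\gamma_v^*\gamma_{v'}=-\gamma_{v'}^*\gamma_v$. The Jacobi identity on $V_2\otimes U_2$ therefore yields
$$t_a^*t_{a'}+t_{a'}^*t_a=2\kappa_3(a,a'),\qquad\kappa_3\in F^\times.$$
Equivalently,

$$(ab,ab)=\kappa_3(a,a)(b,b)\qquad(a\in U_1,\ b\in U_2). \tag{13}$$

The products with values in $U_1$ and $U_2$ satisfy the same law, with constants $\kappa_1,\kappa_2\ne 0$.

By Lemma 4.3(4), each $\Gamma(U_i)$ is a nonzero nondegenerate quadratic space, so it contains a unit vector. For a unit vector $a\in\Gamma(U_1)$ we have $t_a^*t_a=\kappa_3$ and $t_at_a^*=\kappa_2$. Hence $\kappa_2=\kappa_3$, and similarly $\kappa_1=\kappa_3$. Rescale $t$ so that all three constants are $1$. Multiplication by a unit vector of any $U_i$ is then an isometric isomorphism between the other two.

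*Hurwitz's theorem.* Choose unit vectors $a_0\in\Gamma(U_1)$ and $b_0\in\Gamma(U_2)$. Identify $\Gamma(U_1)$ and $\Gamma(U_2)$ with $\Gamma(U_3)$ by $a\mapsto ab_0$ and $b\mapsto a_0b$. This makes $\Gamma(U_3)$ a unital $F$-algebra with a nondegenerate multiplicative quadratic form. Such an algebra has dimension $n\in\{1,2,4,8\}$. This form of Hurwitz's theorem does not assume finite dimensionality [Ka, J].

*The odd parts.* Write $U_i=T_i\oplus N_i$ orthogonally, with $T_i\cong\mathbf 1^{\oplus n}$ and $N_i$ odd of dimension $m-n\le0$. By Lemma 4.3(3) and self-duality, $t$ vanishes on $N_1\otimes N_2\otimes N_3$ and on $T_1\otimes N_2\otimes T_3$.

For orthogonal summands $U_i'\subset U_i$, let $\langle U_1',U_2',U_3'\rangle$ be the full contraction of two copies of the restriction of $t$. It is additive in each argument. By (13) and its two analogues, if one $U_i'$ is all of $U_i$, it equals the product of the dimensions of the other two. Thus
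$$(m-n)^2=\langle N_1,N_2,U_3\rangle=\langle N_1,N_2,T_3\rangle=\langle U_1,N_2,T_3\rangle=(m-n)n.$$
Since $m-n\le0<n$, we get $m=n$. By Lemma 4.3(1), $N_i=0$. ∎

**Proposition 5.6.** *Suppose that $h$ is regular. Then*
$$h\in\{\tfrac32,2,3,4,6,9,12,18,30\}.$$
*If $h\in\{4,9,12,18,30\}$, then $\mathfrak g$ is trivial.*

*Proof.* Take $\mathfrak s$ as in Lemma 5.3. We use Lemmas 4.3 and 5.4 throughout.

*Type $A_1$.* The space $\Gamma(V)$ is symplectic and has dimension at most one. So $V$ is odd, and $2h-4=-n$ for an integer $n\ge0$. Then $S^2V$ is trivial of dimension $n(n-1)/2$. Its summand $\mathfrak p_0$ has dimension
$$d-3+2n=\frac{3n(n-1)}{16-n},$$
which must be an integer between $0$ and $n(n-1)/2$. This forces $n\le10$. Regularity excludes $n=2,4,6,7,8,10$, and integrality excludes $n=3,5,9$. So $h=2$ or $\frac32$.

*Type $A_2$.* Here $h-3\in\mathbb Z_{\le1}$, so regularity gives $h\in\{2,3,4\}$. If $h=4$, then $\mathfrak p_\nu\cong\mathbf 1$, and $\mathfrak g$ is trivial.

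*Types $D_2$ and $D_3$.* Here $m\in\mathbb Z_{\le-1}$, so regularity gives $h=3$.

*Type $D_4$.* If some $U_i$ is odd, then $m\in\mathbb Z_{\le0}$, so $h\in\{3,6\}$. Otherwise Lemma 5.5 gives $h\in\{9,12,18,30\}$, and $\mathfrak g$ is trivial. ∎

## 6. Proofs of the main theorems

### Proof of Theorem A

Suppose that $\mathcal D_d\ne0$. If one root of (2) is regular, Corollary 4.4 and Proposition 5.6 give
$$d\in\{1,3,8,14,28,52,78,133,248\}.$$

Suppose that both roots $h,h'$ are irregular. They are then rational, and $1/h+1/h'=-1/6$. The positive irregular numbers are $1$ and $6/5$. If $h=1$, then $h'=-6/7$ is regular, a contradiction. If $h=6/5$, then $d=0$.

Otherwise both roots are negative. We can then write
$$h=-\frac{6(p+q)}p,\qquad h'=-\frac{6(p+q)}q,\qquad d=-2-\frac{60(p+q)^2}{pq},$$
with $p\le q$ coprime positive integers. The root $h$ is irregular exactly when $p$ divides $4$, $5$ or $6$, and likewise for $h'$ and $q$. Hence $q\le6$. The twelve resulting pairs give exactly $\mathcal N$. ∎

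**Proposition 6.1.** *Let $\mathcal C\ne0$ be a category in which nilpotent endomorphisms have trace zero, for example an abelian one. If $\mathcal C$ contains an exceptional Lie algebra of dimension $d$, then*
$$d\in\mathcal E\cup\{-244,-245,-247,-258\}.$$

*Proof.* We must exclude the eight pairs above with $p\le2$. For these, $h\in3\mathbb Z$ and $h\le-12$. Let $k$ be the least positive integer with $(3k+h)(2k+\beta)=0$. Then $k\le-h/3$. For $0\le j\le k$, the numbers
$$2j+h\pm1,\qquad2j+h-2,\qquad j+h-1,\qquad3j+2h,\qquad2j+2h-\beta$$
are all negative.

The proof of Proposition 3.2 therefore constructs $s_0,\dots,s_{k-1}$. So $\mathcal O_k$ lies in $\mathcal C$ and has nonzero dimension $r_0\cdots r_{k-1}$. At step $k$, the endomorphism $\Phi$ still kills $J_k$ and satisfies (10). But now $\mu_k\Phi=0$, so $\Phi^2=0$. Its trace is $\dim\mathcal O_k\cdot\Pi(u)/u\ne0$, a contradiction. ∎

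### Proof of Theorem B

Let $G=\operatorname{Aut}\mathfrak l$. Choose the regular root $h\in\{4,9,12,18,30\}$ of (2).

*Step 1: $\Lambda^{d+1}\mathfrak g=0$ in $\mathcal D_d$.* Suppose that $Z=\Lambda^{d+1}\mathfrak g$ is nonzero. Since $Z$ is a summand of $Z\otimes Z^*\otimes Z$, all its tensor powers are nonzero. Hence so are all tensor powers of its coevaluation. By Lemma 4.1(1), there is a functor to a nonzero category in which $\mathbf 1$ is a summand of $Z\otimes Z^*$.

Apply Corollary 4.4 to that category. In the resulting closed category, $Z$ is still nonzero. But $\mathfrak g\cong\mathbf 1^{\oplus d}$ there by Proposition 5.6, so $Z=0$. This is a contradiction.

*Step 2: reduction to a Lie algebra over a ring.* Apply Lemma 4.1(2) successively to objects of dimensions $d,d-1,\dots,1$. We obtain a faithful functor $\Psi:\mathcal D_d\to\mathcal C'$ with $\Psi(\mathfrak g)\cong\mathbf 1^{\oplus d}\oplus U$. The object $U$ is a summand of $\Lambda^{d+1}\Psi(\mathfrak g)=0$. So $\Psi(\mathfrak g)$ is a Lie algebra structure on $\mathcal R^d$, where $\mathcal R=\operatorname{End}_{\mathcal C'}(\mathbf 1)$.

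*Step 3: faithfulness.* Let $\mathcal L$ be the $K$-scheme of Lie brackets on $K^d$ that have nondegenerate Killing form and satisfy (1). A $K$-point of $\mathcal L$ is semisimple. It is simple, because the left side of (1) is additive over ideals, whereas the right side has cross terms.

The only simple Lie algebras of our five dimensions, other than the exceptional ones, are $\mathfrak{so}_{13}$ and $\mathfrak{sp}_{12}$. They fail (1), by the formula
$$\operatorname{tr}(\operatorname{ad}x)^4=(n\mp8)\operatorname{tr}x^4+3(\operatorname{tr}x^2)^2 \tag{14}$$
for $\mathfrak{so}_n$ and $\mathfrak{sp}_n$ respectively. So $\mathcal L(K)$ is the $GL_d$-orbit of $\mathfrak l$.

We now use the rigidity argument of Nijenhuis and Richardson [NR]. The tangent space of $\mathcal L$ at $\mathfrak l$ consists of $2$-cocycles. Since $H^2(\mathfrak l,\mathfrak l)=0$, it equals the tangent space of the orbit. Hence $\mathcal L$ is smooth and $\mathcal L\cong GL_d/G$.

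The map $GL_d\to\mathcal L$ is affine and faithfully flat. So after a faithfully flat extension $\mathcal R\to\mathcal R'$, the Lie algebra $\Psi(\mathfrak g)$ becomes isomorphic to $\mathfrak l\otimes\mathcal R'$. Any combination of diagrams that vanishes on $\mathfrak l$ therefore vanishes on $\Psi(\mathfrak g)$. Since $\Psi$ is faithful, it vanishes in $\mathcal D_d$.

*Step 4: fullness.* This is a standard argument in invariant theory. Let $O$ be the orthogonal group of the Killing form $B$ of $\mathfrak l$. The Lie brackets on the vector space $\mathfrak l$ that have Killing form $B$ and satisfy (1) form a closed subvariety of $\Lambda^3\mathfrak l$. By Step 3 it is a single orbit $O/G$.

A $G$-invariant tensor in $\mathfrak l^{\otimes n}$ defines an $O$-equivariant regular map $O/G\to\mathfrak l^{\otimes n}$. Since $O$ is reductive, this extends to an equivariant polynomial map on $\Lambda^3\mathfrak l$. By Weyl's first fundamental theorem for $O$, that map is a linear combination of trivalent diagrams. So the functor is full.

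Finally, $G$ is reductive and $\mathfrak l$ is a faithful self-dual representation. Every irreducible representation of $G$ is therefore a summand of a tensor power of $\mathfrak l$, and the functor is essentially surjective. ∎

**Remark.** Theorem B does not extend to $\mathfrak{so}_8$. By (14) with supertraces, $\mathfrak{osp}(10|2)$ is exceptional of dimension $28$, and none of its exterior powers vanishes.
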